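\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qst}[thm]{Question}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{ex}[thm]{Example}

\newcommand{\out}{\mathrm{Out}(F_r)}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Av}{\mathcal{A}_\varphi}
\newcommand{\K}{\mathcal{K}_r}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\Cyl}{Cyl}

\begin{document}

\title{The axis bundle in the word metric and linear conjugators for fully irreducible outer automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

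\begin{abstract}
We show that two conjugate fully irreducible elements of $\out$ are conjugate by an element whose word length is at most linear in theirs. This is the free group analogue of a theorem of Masur and Minsky on pseudo-Anosov mapping classes. We deduce it from a description of the Handel--Mosher axis bundle in the spine of outer space, with constants depending only on the rank. Every orbit in the axis bundle of $\phi$ spans a uniform quasi-axis, any two such orbits are within a bounded multiple of the translation length of each other, and every point of the spine is displaced by $\phi$ at least in proportion to its distance from the bundle.
\end{abstract}

\maketitle

\section{Introduction}

Fix a free group $F_r$ of rank $r\geq 2$. The group $\out$ acts properly and cocompactly on the \textbf{spine} $\K$ of outer space \cite{cv86}, so the graph metric $d$ on $\K$ is a model for the word metric. An element $\phi\in\out$ is \textbf{fully irreducible} when no nontrivial proper free factor has a $\phi$-periodic conjugacy class. Such a $\phi$ has an attracting tree $T_+$ and an attracting lamination $\Lambda$. Its \textbf{axis bundle} $\Av$, due to Handel and Mosher \cite{hm11}, consists of the points of outer space that map to $T_+$ isometrically on the leaves of $\Lambda$. Handel and Mosher assume that $\phi$ is nongeometric; we use the same definition for all fully irreducible $\phi$. Forgetting edge lengths, we view $\Av$ as a set of vertices of $\K$.

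Bridson and Vogtmann \cite[Question 3]{bv06} asked for a description of the geometry of $\Av$. Handel and Mosher determined its proper homotopy type. Pfaff and Tsang \cite{pt25} found its local combinatorial structure and extracted a complete conjugacy invariant from it. We describe how $\Av$ sits in the group, uniformly in $\phi$. Let $\tau(\phi)=\lim_{n\to\infty} d(X,X\phi^n)/n$ be the \textbf{translation length} of $\phi$ on $\K$.

\begin{thm}\label{thm:bundle}
There is a constant $C$, depending only on $r$, such that every fully irreducible $\phi\in\out$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item Each $Z\in\Av$ satisfies $\tau(\phi)\leq d(Z,Z\phi)\leq C\tau(\phi)$.
\item For any $Z,Z'\in\Av$ there is a $j\in\ZZ$ with $d(Z',Z\phi^j)\leq C\tau(\phi)$.
\item For each vertex $X$ of $\K$ and each $n\neq0$,
\[
C^{-1}\big(|n|\tau(\phi)+d(X,\Av)\big)\leq d(X,X\phi^n)\leq C\big(|n|\tau(\phi)+d(X,\Av)\big).
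\]
\end{enumerate}
\end{thm}

Because $C$ does not depend on $\phi$, we obtain a bound on conjugators. Write $|\cdot|$ for word length with respect to a fixed finite generating set of $\out$.

\begin{thm}\label{thm:conj}
There is a constant $C$, depending only on $r$ and the generating set, such that if $\phi$ is fully irreducible and $\phi'=\psi^{-1}\phi\psi$, then for some $j\in\ZZ$,
\[
|\phi^j\psi|\leq C(|\phi|+|\phi'|).
\]
In particular, $\phi$ and $\phi'$ are conjugate by an element of length at most $C(|\phi|+|\phi'|)$.
\end{thm}

A linear bound is best possible (Example \ref{ex:sharp}). Conjugacy of fully irreducible elements is known to be decidable, see \cite{sela95,los96,fm22}, but we know of no earlier polynomial bound on the word length of a conjugator. We refer to \cite{brs26} for a survey of conjugator length.

\subsection{Geometry of the axis bundle}

Theorem \ref{thm:bundle}(iii) has the form of the displacement estimate for a loxodromic isometry of a hyperbolic space, with $\Av$ as the axis. Algom-Kfir \cite{ak11} proved that each fully irreducible element has a Morse axis in the Cayley graph, with constants that depend on the element. Uniform constants give the following comparisons.

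\begin{cor}\label{cor:intro}
There is a constant $C$, depending only on $r$ and the generating set, such that for every fully irreducible $\phi$:
\begin{enumerate}[label=(\roman*)]
\item some conjugate $\phi_0$ of $\phi$ satisfies $|\phi_0^n|\geq n|\phi_0|/C$ for all $n\geq1$, and
\item the Hausdorff distance between $\Av$ and $\mathcal A_{\phi^{-1}}$ in $\K$ is at most $C\tau(\phi)$.
\end{enumerate}
\end{cor}

\subsection{Motivation from surfaces}

For pseudo-Anosov mapping classes, the linear bound on conjugators is \cite[Theorem 7.2]{mm00}. It was extended to all mapping classes by Tao \cite{tao13}; see also \cite{bd14,ab23}. These proofs rest on subsurface projections and the distance formula, and they do not transfer directly to $\out$. For instance, fold paths need not be quasi-geodesics in the word metric \cite{qr18}. Masur and Minsky also use a uniform lower bound for translation lengths on the curve complex, whose analogue for the free factor complex is posed as a conjecture in \cite{hm26}.

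Our proof uses no hyperbolic complex. We attach to each vertex $X$ of $\K$ a \textbf{level}, which $\phi$ raises by $1$. The main estimate, Theorem \ref{thm:main}, says that
\[
d(X,Z)\leq 3\,d(X,Y)+12
\]
whenever $Z\in\Av$ lies between the levels of $X$ and $Y$, with a margin of boundedly many periods of $\phi$ on each side. There are three ingredients.

1.) In \S\ref{sec:tracks} we use Dunwoody's tracks \cite{dun85} on mapping cylinders to build $1$-Lipschitz self-maps of $\K$. Such a map can be made to fix $X$ and send $Y$ near a prescribed intermediate tree. As in \cite{hm13,hh15}, the Lipschitz property comes from compatibility with collapses.

2.) In \S\ref{sec:thick} we show that in a volume one graph of $\Av$ every loop has length at least $\lambda^{-c}$, where $\lambda$ is the stretch factor and $c=c(r)$. We use Whitehead graphs along segments in the manner of Cashen and Macura \cite{cm11}. Whitehead's lemma is also central to \cite{ak11}.

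3.) In \S\ref{sec:unfold} we unfold a train track toward an arbitrary rose while remaining in $\Av$. The unfolding move is Hatcher's sphere surgery \cite{hat95}, read in a slice of the Guirardel core \cite{gui05} as in \cite{bbc10,cqr17}. It is also close to the peeling move of \cite{pt25}.

The estimate and the results above are proved in \S\ref{sec:main}. All our results concern fully irreducible elements, and we leave the following open.

\begin{qst}
Do conjugate atoroidal elements of $\out$ have conjugators of linearly bounded length?
\end{qst}

\section{Preliminary definitions and notation}\label{sec:prelim}

Throughout, $F=F_r$ and $\phi\in\out$ is fully irreducible. A quantity is \textbf{bounded} if it has an upper bound depending only on $r$.

\subsection{The spine}

A \textbf{free tree} is a simplicial tree $X$ with a free minimal $F$-action. Vertices of valence two are allowed. The \textbf{natural edges} are the segments between consecutive branch points; there are at most $3r-3$ orbits of them. If $X$ has an invariant metric, then $\vol(X)$ is the total length of $X/F$ and $\|\gamma\|_X$ is the translation length of $\gamma\in F$. A \textbf{collapse} $X\to X'$ of free trees contracts each edge in an invariant, possibly empty, set of edges.

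The vertices of $\K$ are the free trees up to equivariant homeomorphism, and two vertices are adjacent when one collapses to the other. Unless we subdivide, a vertex of $\K$ carries its natural edges. The graph $\K$ is connected and locally finite. The group $\out$ acts on the right, with $\|\gamma\|_{X\phi}=\|\phi(\gamma)\|_X$. The action is cocompact with finite stabilizers, so orbit maps are quasi-isometries \cite{cv86}.

The \textbf{ends} of any free tree are identified with the points of $\partial F$. An edge divides $\partial F$ into two clopen \textbf{sides}. A line \textbf{crosses} a subset of $\partial F$ if exactly one of its ends lies in the subset. A \textbf{triple} $\theta$ is a set of three distinct ends. It has a \textbf{center} $\theta(X)$, which is a branch point of $X$. Collapses preserve centers of triples and medians of vertices. \textbf{Projection} to a segment or line always means nearest point projection, extended to ends.

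\begin{lem}[Whitehead]\label{lem:whitehead}
Let $\Omega$ be a finite set of nontrivial conjugacy classes carried by no proper free factor system. Then every nonempty proper clopen set $B\subset\partial F$ is crossed by the axis of an element whose class is in $\Omega$.
\end{lem}

\begin{proof}
In some basis the Whitehead graph of $\Omega$ is connected and has no cut vertex \cite{sta99}. In the Cayley tree of this basis, take a vertex farthest from the base vertex such that the ends beyond it meet both $B$ and its complement. Each outward direction there has all its ends in $B$ or all outside $B$, and both types occur. Some edge of the Whitehead graph joins the two types.
\end{proof}

\subsection{Train tracks and the axis bundle}

Choose a train track representative $g\colon\Gamma\to\Gamma$ of $\phi$ with all valences at least three \cite{bh92}. Give $\Gamma$ the metric of volume one in which $g$ stretches each edge by the \textbf{stretch factor} $\lambda>1$. For $j\in\ZZ$ put
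\[
W_j=\lambda^{-j}\,\widetilde\Gamma\phi^j,\qquad v_j=\vol(W_j)=\lambda^{-j}.
\]
A lift of $g$ gives equivariant surjections $W_j\to W_{j+1}$ that are isometric on edges. Their metric direct limit is $T_+$. These maps, and the maps $W_j\to T_+$, are isometric on each leaf of $\Lambda$. A \textbf{leaf} is a leaf of $\Lambda$ unless we say otherwise. It is determined by its two ends, so it is realized as a line in every free tree.

A \textbf{weak train track} is a metric free tree $U$ with an equivariant map $\pi\colon U\to T_+$ that is isometric on each leaf. We write $\pi$ for all these maps and use them to identify the realizations of a leaf in different weak train tracks. The axis bundle $\Av$ is the set of weak train tracks. It does not change when $\phi$ is replaced by a positive power. If $U$ is a weak train track, then so is $\lambda^{-1}U\phi$.

We use the following standard facts from \cite{bh92,bfh97}. Here $\Lambda^-$ is the attracting lamination of $\phi^{-1}$.
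\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The transition matrix of $g$ is primitive. At each vertex of $\Gamma$, the \textbf{Whitehead graph} of $\Lambda$, whose vertices are the directions and whose edges are the turns taken by leaves, is connected.
\item\label{F2} No leaf contains a periodic ray, and no leaf has both ends in the boundary of a proper free factor.
\item\label{F3} No leaf of $\Lambda^-$ shares an end with a leaf of $\Lambda$. If $\gamma\neq1$ lies in a proper free factor, then every leaf of $\Lambda^-$ is a limit of axes of elements in the classes $\phi^{-n}(\gamma)$, $n>0$.
\item\label{F4} (Bounded cancellation.) Let $U$ be a metric free tree and let $f$ be an equivariant $1$-Lipschitz map from $U$ to $T_+$ or to some $W_j$. Then $f([a,b])$ lies in the closed $\vol(U)$-neighborhood of $[f(a),f(b)]$.
\end{enumerate}

We write $a\preceq b$ if $a\leq\lambda^cb$ for a bounded $c$. A primitive matrix of bounded size has a positive power with bounded exponent $m$. Hence $\lambda^m\geq2$, and every edge of $W_j$ has length at least $v_{j+m}$. In particular, bounded numbers are $\preceq1$.

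\begin{lem}\label{lem:proj}
Let $f$ be as in \ref{F4}, and let $\alpha,\beta\subset U$ be segments or lines on which $f$ is isometric.
\begin{enumerate}[label=(\alph*)]
\item For $a\in U$, the projection of $f(a)$ to $f(\alpha)$ is within $\vol(U)$ of the image of the projection of $a$ to $\alpha$.
\item If $f(\alpha)\cap f(\beta)$ contains a segment $I$, then $\alpha$ and $\beta$ agree over the points of $I$ at distance more than $\vol(U)$ from its endpoints.
\end{enumerate}
\end{lem}

\begin{proof}
Let $t\in\alpha$ be the projection of $a$, and let $t'\in\alpha$ lie over the projection of $f(a)$. Then $t\in[a,t']$, and the distance from $f(t)$ to $[f(a),f(t')]$ is the distance from $t$ to $t'$. So (a) follows from \ref{F4}. For (b), restrict $\alpha$ and $\beta$ to their parts over $I$ and apply (a) to the endpoints of $\beta$.
\end{proof}

\subsection{Recurrence of leaves}

\begin{lem}\label{lem:rec}
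There is a bounded $c_0$ with the following property. In $T_+$ for any $s>0$, and in $W_j$ for any $s\geq v_j$, every leaf segment of length at least $\lambda^{c_0}s$ contains a translate of every leaf segment of length at most $s$.
\end{lem}

\begin{proof}
The set of turns taken by the $g^n$-images of edges increases with $n$, and is constant once it fails to increase. With \ref{F1}, this gives a bounded $m$ such that the $g^m$-image of each edge takes every turn of $\Lambda$. Let $i$ be largest such that all edges of $W_i$ have length at least $s$. Then $v_i\preceq s$, and $i\leq j$ in the case of $W_j$. A leaf segment of length at most $s$ lies in two consecutive edges of $W_i$. A leaf segment of length $2v_{i-m}$ contains the image of an edge of $W_{i-m}$, hence a translate of that pair of edges.
\end{proof}

\begin{lem}\label{lem:leaves}
The lamination $\Lambda$ has the following properties.
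\begin{enumerate}[label=(\alph*)]
\item Every nonempty proper clopen subset of $\partial F$ is crossed by a leaf. Hence, in any free tree, every edge lies on a leaf and the Whitehead graph of $\Lambda$ at every vertex is connected.
\item Let $A$ be a proper free factor and $H\subset W_j$ an $A$-invariant union of segments such that $H/A$ has total length at most $30rv_j$. Then leaf segments in $H$ have length $\preceq v_j$.
\item An oriented leaf segment $J\subset W_0$ with $|J|\geq1$ has two different forward extensions to leaf segments of a common length $\preceq|J|$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By \ref{F1}, any two leaves are joined by a chain of leaves in which consecutive leaves share an edge of $W_j$. For $j$ very negative, consecutive leaves share a very long segment of $W_0$. Now observe:
\begin{equation}\label{eq:close}
\text{if two lines share a segment of length $2s$, then an end of one and an end of the other have Gromov product $\geq s$.}
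\end{equation}
So if a clopen set is crossed by no leaf, it contains all ends of leaves or none. These ends are dense in $\partial F$.

(b) Discarding partial edges changes the length of a leaf segment by at most $2v_j$, so we may assume $H$ is a union of $n\preceq1$ orbits of edges. If $h\notin A$, then $H\cap hH$ has at most $n^2$ edges. Otherwise two of its edges would be in the same orbit under both $A$ and $hAh^{-1}$, whereas $A\cap hAh^{-1}=1$. Suppose $H$ contains a leaf segment of length $\lambda^{c_0}(n^2+2)v_j$. By Lemma \ref{lem:rec}, any $n^2+2$ consecutive edges of a leaf lie in a translate $hH$. The coset $hA$ does not change when we shift these edges by one. So the whole leaf lies in $hH$, contradicting \ref{F2}.

(c) Extend $J$ forward along a leaf. By Lemma \ref{lem:rec}, an extension $J_1$ of length $\preceq|J|$ contains a later translate of $J$, and an extension $J_2$ of length $\preceq|J|$ contains a later translate of $J_1$. Thus $J_2$ contains a later translate $hJ$ with the same orientation as $J$: if the first translate is reversed, then $J_1$ contains $J$ in both orientations. If $J_2$ were the only extension of its length, a leaf containing $J$ would contain $hJ,h^2J,\dots$ in order. It would then have a periodic ray, contradicting \ref{F2}.
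\end{proof}

\section{Lipschitz maps of the spine}\label{sec:tracks}

In this section we construct the maps from which all our upper bounds on $d$ come. The automorphism $\phi$ plays no role here.

\begin{constr}[Resolutions]
Let $S$ and $Z$ be free trees and $p\colon S^{(0)}\to Z^{(0)}$ an equivariant map of their vertex sets. Join each vertex $v$ of $S$ to $p(v)$ by an edge. For each edge $[v,v']$ of $S$, attach a polygon along $[v,v']$, the two joining edges, and the path $[p(v),p(v')]\subset Z$. Triangulate the polygons equivariantly by diagonals. The resulting complex $\Cyl(p)$ deformation retracts to $Z$, so it is simply connected. By minimality, every edge of $Z$ lies on some polygon.

A \textbf{placement} in a free tree $X$ is an equivariant map $\sigma\colon\Cyl(p)^{(0)}\to X^{(0)}$. On each edge $[a,b]$ of $\Cyl(p)$ mark one point for each edge of $[\sigma(a),\sigma(b)]$, in order, labeled by that edge. In each triangle, join the pairs of points with the same label by disjoint arcs. This is possible because three vertices of $X$ span a tripod. The components of the union of the arcs are the \textbf{tracks}. Since $\Cyl(p)$ is simply connected, each track separates it and the graph dual to the tracks is a tree \cite{dun85}. The labels give an equivariant map from this tree to $X$ sending edges to edges, so $F$ acts freely on it. The \textbf{resolution} $R(X,\sigma)$ is its minimal subtree.
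\end{constr}

\begin{lem}\label{lem:tracks}
Let $\sigma$ be a placement in $X$.
\begin{enumerate}[label=(\alph*)]
\item If $c\colon X\to X'$ is a collapse, then $d(R(X,\sigma),R(X',c\sigma))\leq1$.
\item Orient the edges of $X$ equivariantly. Let $\sigma'$ be a placement such that, for each vertex $a$, either $\sigma'(a)=\sigma(a)$ or an oriented edge runs from $\sigma(a)$ to $\sigma'(a)$. Then $d(R(X,\sigma),R(X,\sigma'))\leq2$.
\item If $\sigma$ agrees on $S^{(0)}$ with a collapse $S\to X$, then $R(X,\sigma)=X$.
\item Let $Z\to\overline Z$ be a collapse. Suppose that for each uncollapsed edge $e$ there is an edge $\eps_e$ of $X$ with the following property. Whenever $[v,v']$ is an edge of $S$, the path $[p(v),p(v')]$ has vertices $z_0,\dots,z_m$, and $e=[z_i,z_{i+1}]$, the edge $\eps_e$ separates
\[
\sigma\{v,z_0,\dots,z_i\}\quad\text{from}\quad\sigma\{z_{i+1},\dots,z_m,v'\}.
\]
Then $R(X,\sigma)$ collapses to $\overline Z$.
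\end{enumerate}
\end{lem}

\begin{proof}
(a) Passing to $c\sigma$ deletes the tracks labeled by collapsed edges. This collapses the dual tree, and hence its minimal subtree.

(b) Subdivide the edges of $X$ at their midpoints, and place $a$ at the midpoint of $[\sigma(a),\sigma'(a)]$. Collapsing all initial half-edges gives $(X,\sigma)$, and collapsing all terminal half-edges gives $(X,\sigma')$. Apply (a).

(c) An edge of $S$ meets one track if it survives in $X$, and none otherwise. So the map from $S$ to the dual tree induces an equivariant section of the map from the dual tree to $X$. The image of this section is a copy of $X$, and it is the minimal subtree.

(d) The boundary of a polygon containing $e$ has exactly two points labeled $\eps_e$. One is on $e$, and the other is on an edge of $S$, which lies on no other polygon. Hence the track through the point of $e$ labeled $\eps_e$ meets $Z$ only in that point. Choose these tracks equivariantly and collapse the edges dual to all other tracks. Then $\overline Z$ embeds equivariantly in the resulting tree, so it is the minimal subtree.
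\end{proof}

\begin{df}[Pinnings]
A \textbf{pinning} $\sigma$ assigns equivariantly to each vertex $a$ of $\Cyl(p)$ either a triple $\theta$ or a formal median $\med(\theta_1,\theta_2,\theta_3)$ of three triples. It gives a placement $\sigma_X$ in every free tree $X$, where $\sigma_X(a)$ is $\theta(X)$ or the median of the $\theta_i(X)$. We write $R_\sigma(X)=R(X,\sigma_X)$.
\end{df}

Since collapses preserve centers and medians, Lemma \ref{lem:tracks}(a) gives the following.

\begin{cor}\label{cor:lip}
For every pinning $\sigma$ and all vertices $X,Y$ of $\K$, we have $d(R_\sigma(X),R_\sigma(Y))\leq d(X,Y)$.
\end{cor}

\section{Thickness of the axis bundle}\label{sec:thick}

The goal of this section is the following lower bound.

\begin{prop}\label{prop:thick}
If $U$ is a weak train track, then $\vol(U)\preceq\|\gamma\|_U$ for every $\gamma\neq1$.
\end{prop}

We deduce it in \S\ref{subsec:short} from a statement about the trees $W_j$.

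\begin{prop}\label{prop:neutral}
If $\gamma\neq1$ lies in a proper free factor and $\|\gamma\|_{W_j}\leq30rv_j$ for $2k+1$ consecutive values of $j$, then $k$ is bounded.
\end{prop}

\subsection{Connectivity along leaves}\label{subsec:conn}

Let $\gamma$ be as in Proposition \ref{prop:neutral}. Applying a power of $\phi$, we assume the inequality holds for $|j|\leq k$.

For some bounded $q$, the $g^q$-image of an edge $e$ crosses $e$ in its interior, preserving orientation. Iterating a lift of $g^q$ on a lift of $e$ gives a leaf $L_0$ and an automorphism $\Phi$ representing $\phi^q$ that fixes both ends of $L_0$. The lift stretches $L_0$ by $\lambda^q$, so by bounded cancellation these ends are attracting fixed points of $\Phi$ on $\partial F$. Put
\[
\Omega_N=\{\phi^{qi}(\gamma)\mid0\leq i\leq N\},\qquad t_0=180r^2(2r+1).
\]
An \textbf{$N$-axis} is the axis of an element whose class is in $\Omega_N$. We only consider $N\leq2r+t_0$, and we may assume $k\geq q(2r+t_0)$.

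For $j=0$ and $j=-k$, each class in $\Omega_N$ has length at most $30rv_j$ in $W_j$. A longest edge of $W_j$ has length at least $v_j/(3r)$. Therefore
\begin{equation}\label{eq:few}
\text{a longest edge of $W_0$ or of $W_{-k}$ lies on at most $90r^2(N+1)$ of the $N$-axes.}
\end{equation}
Let $\mathcal F_N$ be the smallest free factor system carrying $\Omega_N$ \cite[\S2.6]{bfh00}. If $\mathcal F_{N+1}=\mathcal F_N$, then $\mathcal F_N$ carries its $\phi^q$-image, so it is $\phi^q$-invariant and equals $\{[F]\}$. A chain of nonempty free factor systems has at most $2r-1$ terms. Thus Lemma \ref{lem:whitehead} applies to $\Omega_N$ for all $N\geq2r$.

Call a subset $P$ of a set $B\subset\partial F$ \textbf{saturated} in $B$ if it is crossed by no $N$-axis with both ends in $B$. Let $B_0=\partial F\smallsetminus\partial L_0$. By \ref{F2}, every axis has both ends in $B_0$.

\begin{lem}\label{lem:global}
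For some $N$ with $2r\leq N\leq2r+t_0$, the set $B_0$ has no partition into two nonempty open saturated sets.
\end{lem}

\begin{proof}
Let $N\geq2r$, and partition $B_0$ into $t$ nonempty open saturated sets. Choose two longest edges $e,e'$ on $L_0\subset W_0$ such that each part has an end projecting between them. The ends of one part that project between $e$ and $e'$ form a clopen subset of $\partial F$, so they are crossed by a $2r$-axis. This axis has both ends in that part, and so passes through $e$ or $e'$. By \eqref{eq:few}, $t\leq t_0$.

There is therefore a finest such partition $\mathcal P_N$, with at most $t_0$ parts. The partition $\mathcal P_{N+1}$ is coarser than both $\mathcal P_N$ and $\Phi\mathcal P_N$. For some $N<2r+t_0$ all three have the same size, and so coincide. Then $\mathcal P=\mathcal P_N$ is $\Phi$-invariant, so its parts are not crossed by axes of any $\phi^{qi}(\gamma)$ with $i\in\ZZ$. By \ref{F3} for $\phi^q$, each leaf of $\Lambda^-$ has both ends in one part.

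Suppose leaves $L,L'$ of $\Lambda^-$ share an edge in the universal cover of a train track for $\phi^{-1}$. Choose an open neighborhood $O$ of $\partial L_0$ that misses their four ends and satisfies $\Phi(O)\subset O$. For $n>0$, the ends of $\Phi^{-n}L$ and $\Phi^{-n}L'$ lie in the compact set $\partial F\smallsetminus O$, where distinct parts are a positive distance apart. The overlap of these two leaves tends to infinity with $n$. By \eqref{eq:close} they lie in the same part for large $n$, and hence so do $L$ and $L'$. By \ref{F1} for $\phi^{-1}$, all leaves of $\Lambda^-$ lie in one part. Their ends are dense, so $\mathcal P$ has only one part.
\end{proof}

Fix this $N$. We next show that the connectivity is visible at a controlled scale. For an open leaf segment $I\subset W_0$, let $B(I)$ be the clopen set of ends whose projection to $\overline I$ lies in $I$. Only finitely many $N$-axes cross $B(I)$. By Lemma \ref{lem:whitehead}, every nonempty clopen saturated subset of $B(I)$ contains an end of one of them. So the minimal such subsets form a finite partition of $B(I)$. We call them the \textbf{pieces} of $I$.

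\begin{lem}\label{lem:local}
There is an $M$ with $1\leq M\preceq1$ such that, for each open leaf segment $I\subset W_0$ of length $4M$, all ends projecting to the closed middle half of $I$ lie in one piece.
\end{lem}

\begin{proof}
By Lemma \ref{lem:leaves}(b), there is a $D$ with $1\leq D\preceq1$ that bounds the overlap of an $N$-axis with a leaf. Parametrize leaves by arclength, and call the parameter of the projection of an end its position. The positions of the two ends of an $N$-axis differ by at most $D$.

Let $I=(a,b)$ with $b-a>2D$. Say that a set of ends \textbf{spans} $I$ if it contains an end of position at most $a+D$ and an end of position at least $b-D$. Let $t(I)$ be the number of pieces of $I$ that span $I$. We claim:
\begin{equation}\label{eq:span}
\text{if $I\subset I'$ and a piece $P$ of $I'$ spans $I$, then $P$ contains a spanning piece of $I$.}
\end{equation}
Indeed, $P\cap B(I)$ is a union of pieces of $I$. Take the ends in $P$ of position at most $a$, together with those pieces of $I$ in $P$ that have an end of position at most $a+D$. If no such piece spans $I$, this is a nonempty proper clopen subset of $P$ that is saturated in $B(I')$. That contradicts the minimality of $P$.

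By \eqref{eq:span}, $t(I')\leq t(I)$. When equality holds, inclusion gives a bijection between the spanning pieces of $I$ and those of $I'$.

Choose $M_0$ with $3D\leq M_0\preceq1$ such that each leaf segment of length $M_0$ contains a longest edge at distance more than $D$ from its endpoints. Each spanning piece contains both ends of an $N$-axis through that edge, or the edge would divide it into two saturated sets. So $t$ is bounded on these segments, by \eqref{eq:few}. Put $M_{i+1}=6\lambda^{c_0}M_i$. By Lemma \ref{lem:rec},
\[
\max_{|I|=M_{i+1}}t(I)\leq\min_{|I|=5M_i}t(I)\leq\max_{|I|=M_i}t(I).
\]
The second inequality is thus an equality for some bounded $i$. Set $M=M_i$. Then $t(I)$ takes a constant value $t$ on all leaf segments with length in $[M,5M]$.

Suppose $I=(a,a+4M)$ and $\xi$ projects to its middle half. The piece of $\xi$ contains an end of an $N$-axis crossing $B(I)$. This end projects within $D$ of an endpoint of $I$, say $a$. By \eqref{eq:span} the piece contains a spanning piece of $(a,a+M)$, so by the bijection it spans $I$. Conversely, each spanning piece has an end projecting to the middle half, since $2M>D$. It remains to show that $t=1$.

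Along $L_0$, put $I_n=(nM,(n+4)M)$. Use the bijections with the spanning pieces of $I_n\cup I_{n+1}$ to label the spanning pieces of all the $I_n$ consistently by $1,\dots,t$. Each $\xi\in B_0$ projects to the middle half of some $I_n$, and receives a label that does not depend on $n$. The two ends of an $N$-axis project to a common middle half, so they receive the same label. This partitions $B_0$ into $t$ nonempty open saturated sets. By Lemma \ref{lem:global}, $t=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:neutral}]
Let $E$ be a longest edge of $W_{-k}$, and color each end by its side of $E$. Let $L$ be a leaf through $E$, realized in $W_0$. Mark on $L$ the projections of the ends of the $N$-axes through $E$. By \eqref{eq:few}, the number $n$ of marks is bounded.

If $I\subset L$ has no marks, then each color class in $B(I)$ is saturated. Consider a complementary interval of the marks with length at least $4M$. By Lemma \ref{lem:local}, all ends that project to it at distance at least $M$ from its endpoints have the same color. Call this the color of the interval. The two unbounded intervals have different colors, because $L$ passes through $E$ and the sides of $E$ are open.

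Put $s_i=4\lambda^{ci}M$, for a bounded $c$ chosen below. For some $i\leq n$, no complementary interval has length in $[s_i,s_{i+1})$. Among the intervals of length at least $s_{i+1}$, two consecutive ones have different colors. The segment between them has length at most $ns_i$. Lengthen it by $M$ at each end. Then apply Lemma \ref{lem:leaves}(c), first forward and then backward, to extend it to a leaf segment $J$ that leaves $L$ at both ends. We have $|J|\leq\lambda^{c'}s_i$, where $c'$ is bounded independently of $c$. Choose $c$ with $\lambda^c\geq\lambda^{c'}+1$. The two points where $J$ leaves $L$ then lie in our two intervals, at distance at least $M$ from their endpoints. So every line containing $J$ in $W_0$ has ends of different colors, and thus passes through $E$ in $W_{-k}$.

By Lemma \ref{lem:rec}, a segment of $L$ of length $m\lambda^{c_0}|J|$ contains distinct translates $h_1J,\dots,h_mJ$. So $L$ contains the distinct edges $h_1E,\dots,h_mE$ of $W_{-k}$. Their images in $W_0$ lie within a distance of this segment that is independent of $m$. The map $W_{-k}\to W_0$ is isometric on $L$, so letting $m\to\infty$ gives
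\[
\lambda^k/(3r)\leq|E|\leq\lambda^{c_0}|J|\preceq1.
\]
None of the exponents chosen above depends on $k$. Hence $k$ is bounded.
\end{proof}

\subsection{Short subgraphs}\label{subsec:short}

\begin{lem}\label{lem:junction}
Let $U$ be a weak train track and $G\subset U/F$ a proper union of natural edges, of total length $s$. Let $\widetilde G$ be a component of its preimage with nontrivial stabilizer $A$. Then leaf segments in $\widetilde G$ have length $\preceq s$.
\end{lem}

\begin{proof}
The group $A$ is a proper free factor. Choose $j$ with $s\leq v_j<\lambda s$, and points $u\in\widetilde G$ and $w\in W_j$ with $\pi(u)=\pi(w)$. Let $H\subset W_j$ be the convex hull of $Aw$. Take as its vertices its branch points and the points of $Aw$. Then $H/A$ has at most $3r$ edges.

Let $J\subset\widetilde G$ be a segment of a leaf, and let $J'$ be the corresponding segment of that leaf in $W_j$. Each endpoint of $J$ is within $s$ of $Au$. By Lemma \ref{lem:proj}(a), $H$ contains $J'$ except for at most $2v_j$ at each end.

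Suppose a subsegment $\alpha\subset J'$ lies in a single edge of $H$. For $1\neq a\in A$, the segment $a\alpha$ projects to an endpoint of $\alpha$. By Lemma \ref{lem:proj}(a), $\pi(a\alpha)$ misses the part of $\pi(\alpha)$ at distance more than $v_j$ from its endpoints. The corresponding part of $J$ is therefore disjoint from its $A$-translates, and embeds in $G$. So $|\alpha|\leq s+2v_j\leq3v_j$.

It follows that, after removing $5v_j$ from each end, $J'$ lies in the union of the edges of $H$ of length at most $3v_j$. Apply Lemma \ref{lem:leaves}(b) to this union.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:thick}]
Suppose $U/F$ has an embedded loop of length less than $\lambda^{-K}\vol(U)$, with $K$ large. Some natural edge has length at least $\vol(U)/(3r)$. Ordering the natural edges by length, we find a proper subgraph $G$ containing the loop, of total length $s$, such that every natural edge outside $G$ has length at least
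\[
s'=\frac{s}{3r}\Big(\frac{\lambda^K}{3r}\Big)^{1/(3r)}.
\]
Let $\widetilde G$ and $A$ be as in Lemma \ref{lem:junction}. Form a graph whose vertices are the natural edges of $U$ that meet $\widetilde G$ without lying in it, two being adjacent if they lie on a common leaf. The group $A$ acts on this graph with at most $6r$ orbits of vertices.

Every component of this graph is infinite. Otherwise the ends lying beyond the edges in one component would form a nonempty proper clopen set. No leaf would cross this set, since a leaf entering $\widetilde G$ must leave it by Lemma \ref{lem:junction}. This would contradict Lemma \ref{lem:leaves}(a). A connected set of $6r+1$ vertices contains two in the same orbit. So there is a path $E_0,\dots,E_m=\gamma E_0$ with $m\leq6r$ and $1\neq\gamma\in A$.

Let $j$ be such that $4v_j\leq s'$ and all leaf segments in $\widetilde G$ have length at most $v_j$. Consider the point of $E_i$ at distance $2v_j$ from $\widetilde G$. By Lemma \ref{lem:proj}(b), it corresponds to the same point $w_i\in W_j$ on every leaf through $E_i$. Then $w_m=\gamma w_0$, and consecutive $w_i$ are at most $5v_j$ apart. Hence $\|\gamma\|_{W_j}\leq30rv_j$.

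By Lemma \ref{lem:junction}, these $j$ form an interval of length at least $K/(3r)$ minus a bounded number. Proposition \ref{prop:neutral} now bounds $K$.
\end{proof}

\section{Unfolding toward a rose}\label{sec:unfold}

In this section we locate an arbitrary free tree along the axis bundle. We then show that a rose maps efficiently to a weak train track lying a bounded number of periods ahead of it.

\subsection{The scale of a free tree}

Let $L$ be a leaf, parametrized by arclength, and let $\xi$ be an end. By Lemma \ref{lem:proj}(a) for the maps $W_j\to W_{j'}$, the projections of $\xi$ to $L$ in the trees $W_j$ converge as $j\to\infty$. Call the limit $\pos_L(\xi)$, with the values $\pm\infty$ at the ends of $L$. The projection in $W_j$ is within $v_j$ of $\pos_L(\xi)$.

\begin{df}[Scale and level]
An edge $\eps$ of a free tree $X$ \textbf{cuts} the segment $[s,t]$ of $L$ if all ends with $\pos_L<s$ lie on one side of $\eps$, called the negative side, and all ends with $\pos_L>t$ lie on the other. The \textbf{scale} $\rho(X)$ is the infimum of the $\rho$ such that every segment of length $\rho$ of every leaf is cut by an edge of $X$. The \textbf{level} of $X$ is $\lev(X)=-\log_\lambda\rho(X)$.
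\end{df}

\begin{lem}\label{lem:scale}
We have $0<\rho(X)<\infty$ and $\lev(X\phi)=\lev(X)+1$. Collapsing $X$ does not decrease $\rho$.
\end{lem}

\begin{proof}
The projection of $\xi$ to $L$ is the center of the triple $\partial L\cup\{\xi\}$. An equivariant quasi-isometry $W_0\to X$ preserves centers up to a uniform error. So if $\pos_L(\xi')-\pos_L(\xi)$ exceeds a constant depending on $X$ and $\phi$, then $\xi'$ projects strictly ahead of $\xi$ in $X$. Thus $\rho(X)<\infty$.

The values of $\pos_L$ are dense, so disjoint segments of $L$ are cut by different edges. Only finitely many edges separate $\{\pos_L<0\}$ from $\{\pos_L>1\}$. Thus $\rho(X)>0$. The formula for $\lev(X\phi)$ follows from $W_{j+1}=\lambda^{-1}W_j\phi$. A collapse preserves the sides of the surviving edges, which gives the last statement.
\end{proof}

\begin{lem}\label{lem:side}
Suppose an edge $\eps$ of $X$ cuts $[s,t]\subset L$. Let $\theta$ be a triple such that $\pi(\theta(W_b))$ projects to a point of $L$ less than $s-2v_b$. Then $\theta(X)$ is on the negative side of $\eps$.
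\end{lem}

\begin{proof}
By Lemma \ref{lem:proj}(a), the center $\theta(W_b)$ projects to a point of $L$ less than $s-v_b$. Only one direction at this center can contain ends with a larger projection. So two ends of $\theta$ have $\pos_L<s$.
\end{proof}

\subsection{The unfolding}

\begin{prop}\label{prop:unfold}
There is a bounded $c_1$ with the following property. Let $X/F$ be a rose, let $o$ be a vertex of $X$, and suppose $v_b\leq V\leq\lambda^{-c_1}\rho(X)$. Then there are a weak train track $U$ with $V\leq\vol(U)\leq2V$, equivariant maps
\[
X\xrightarrow{\ f\ }U\xrightarrow{\ h\ }W_b
\]
with $h$ commuting with the maps to $T_+$, and a triple $\theta_o$, such that:
\begin{enumerate}[label=(\alph*)]
\item $hf$ is injective on each edge of $X$, and
\item the centers of $\theta_o$ in $X$, $U$ and $W_b$ are $o$, $f(o)$ and $hf(o)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a map with three gates.} Let $a_1,\dots,a_r$ be the basis for which the edges at $o$ are $[o,a_i^{\pm1}o]$. On $W_b$, the function $w\mapsto\sum_i d_{W_b}(w,a_iw)$ is convex, piecewise linear and proper. Its derivative in a direction $\delta$ is $2r-2n_\delta$, where $n_\delta$ of the $2r$ segments $[w,a_i^{\pm1}w]$ start in the direction $\delta$. Let $w$ be an extreme point of its set of minima. Then every $n_\delta\leq r$. If only two directions were used, the function would be locally constant along both, and $w$ would not be extreme. So at least three directions are used.

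Define $f_0\colon X\to W_b$ by sending $o$ to $w$ and edges to geodesics. Each direction at $o$ begins a ray on which $f_0$ is injective. Choose three such rays whose images start in different directions, and let $\theta_o$ consist of their ends. Then (a) and (b) hold for every factorization $f_0=hf$ through a free tree.

\emph{Step 2: a long leaf segment crossing an edge of $X$.} Say that an edge of a free tree \textbf{crosses} a natural edge $\eps$ of $X$ if each of its sides meets each side of $\eps$. Write $\rho=\rho(X)$, and take a segment $I$ of length $\rho/2$ of a leaf $L$ that is cut by no edge of $X$. If $c_1$ is large, there are edges $e_0,\dots,e_{4r+1}$ of $W_b$ in order along $I$, more than $v_b$ from its endpoints, with consecutive ones at least $\rho/(20r)$ apart. Let $A_i\subset\partial F$ be the side of $e_i$ containing the negative end of $L$.

The convex hulls in $X$ of $A_0$ and $\partial F\smallsetminus A_{4r+1}$ share a vertex $x$, since an edge separating them would cut $I$. For each odd $i$ choose $\xi_i\in A_i\smallsetminus A_{i-1}$. There are $2r+1$ of these ends and $2r$ directions at $x$. So two of them, $\xi_i$ and $\xi_j$ with $j\geq i+2$, lie in one direction. The first edge $\eps$ of that direction lies in the hulls of both $A_i$ and $\partial F\smallsetminus A_{i+1}$. Hence every edge of the leaf segment between $e_i$ and $e_{i+1}$ crosses $\eps$.

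\emph{Step 3: splitting.} Subdivide $X$ to make $f_0$ simplicial, and keep writing $\eps$ for the natural edge of Step 2. Suppose we have a factorization $f_0=hf$ through $U$, in which $f$ and $h$ send edges to edges and $h$ preserves their lengths. Suppose also that $J\subset U$ is a nontrivial path of edges crossing $\eps$, mapped isometrically by $h$ to a leaf segment. Initially $U=W_b$ and $J$ is the segment of Step 2.

The edges of $U$ that cross $\eps$ form a finite subtree. Let $u$ be a valence one vertex of this subtree and $e$ its incident edge there. Every other direction of $U$ at $u$ has all its ends on one side of $\eps$. This divides these directions into two sets $D_+$ and $D_-$, which are nonempty because $e$ crosses $\eps$.

Call a line of $X$ \textbf{legal} if $f$ is injective on it. Every turn not folded by $f$ lies on a legal line, by Step 1. If the image of a legal line turns from $D_+$ to $D_-$, then the line contains $\eps$, so $f(\eps)$ lies in the closure of the union of the directions in $D_+\cup D_-$. These closures are disjoint for different choices of $u$, and there are at least two choices. So we can choose $u$ such that no legal line has an image turning from $D_+$ to $D_-$.

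Now equivariantly replace $u$ by two vertices $u_\pm$ and $e$ by two edges $e_\pm$ of length $|e|$. The edge $e_\pm$ ends at $u_\pm$, where we attach the directions in $D_\pm$, and the two edges share their other endpoint. On quotient graphs this undoes a Stallings fold of two edges with distinct terminal vertices. So the result is a free tree $U'$ that folds onto $U$, with $\vol(U')=\vol(U)+|e|$.

At a vertex of $X$ mapping to $u$, the images of the directions meet exactly one of $D_+$ and $D_-$. This says whether to lift the vertex to $u_+$ or $u_-$, and so determines an equivariant lift of $f$ to $U'$.

The path $J$ does not turn from $aD_+$ to $aD_-$ for any $a\in F$. If it did, each side of $a\eps$ would meet each side of $\eps$, which is impossible for two edges of the tree $X$. Delete an extreme edge of $J$ if it is $ae$ and $au$ is the corresponding endpoint of $J$. The rest of $J$ lifts to a path $J'\subset U'$ with $|J'|\geq|J|-2|e|$. All edges of $J'$ cross $\eps$. Indeed, only the translates of $e_\pm$ have new sides. If $ae_\pm\subset J'$, then one of its sides contains a side of $ae$, and the other contains a side of the edge of $J$ in $aD_\pm$. So we may repeat the construction with $U'$ and $J'$.

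\emph{Step 4: the result is a weak train track.} Each split increases the volume by the length of an edge of $W_b$, and shortens $J$ by at most twice that. If $c_1$ is large, we can therefore continue until the volume $V'$ first reaches or exceeds $V$. At that time $V'\leq2V$ and
\[
|J|\geq\rho/(20r)-4V\geq4\lambda^{c_0}V'.
\]
Let $L'$ be any leaf, viewed in $T_+$. By Lemma \ref{lem:rec}, each segment $[nV',(n+4)V']$ of $L'$ lifts isometrically under $\pi h$ to a segment $\alpha_n$ in a translate of $J$. By Lemma \ref{lem:proj}(b), $\alpha_n$ and $\alpha_{n+1}$ agree over $(n+\frac52)V'$. So the parts of the $\alpha_n$ over $[(n+\frac32)V',(n+\frac52)V']$ join up to a line of $U$ mapped isometrically onto $L'$. By Lemma \ref{lem:proj}(b) again, the image of this line in $W_b$ is the realization of $L'$. The line therefore has the ends of $L'$, and $\pi h$ is isometric on leaves.
\end{proof}

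\section{Distance to the axis bundle}\label{sec:main}

We now combine the previous three sections.

\subsection{The main estimate}

\begin{thm}\label{thm:main}
There is a bounded integer $\kappa>0$ with the following property. If $Z$ is a weak train track and $X,Y$ are free trees with
\[
\lambda^{\kappa}\rho(Y)\leq\vol(Z)\leq\lambda^{-\kappa}\rho(X),
\]
then $d(X,Z)\leq3\,d(X,Y)+12$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:scale} we may collapse $X/F$ to a rose. It then suffices to prove $d(X,Z)\leq3\,d(X,Y)+8$.

\emph{Choices.} By Proposition \ref{prop:thick} there is a bounded $c_2$ such that, for any weak train track $U$, every loop in $U/F$ contains a natural edge of length at least $\lambda^{-c_2}\vol(U)$. Call such an edge \textbf{long}. Put
\[
V=3\lambda^{c_2}\vol(Z),\qquad\delta=\lambda^{-c_2}\vol(Z)/(3r).
\]
For a suitable bounded $\kappa$, the hypothesis gives $V\leq\lambda^{-c_1}\rho(X)$ and $\rho(Y)<\delta/3$. Choose $b$ with $v_b\leq\delta/20$. Let $U,f,h,\theta_o$ be given by Proposition \ref{prop:unfold}, and give $U$ its natural edges. Collapsing the edges that are not long gives a free tree $\overline U$.

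A long edge $E$ of $U$ has length at least $3\vol(Z)$. By Lemma \ref{lem:proj}(b), its midpoint corresponds to the same point $m_E\in Z$ on every leaf through $E$. Subdivide $Z$ at the points $m_E$, which form at most $3r-3$ orbits. Each long natural edge of $Z$ then contains an edge of length at least $\delta$. So collapsing the edges shorter than $\delta$ gives a free tree $\overline Z$.

Let $e$ be a long edge of $U$, or an edge of $Z$ of length at least $\delta$. Choose a leaf through $e$, and an edge $\eps_e$ of $Y$ that cuts the middle third of $e$ on this leaf. Each endpoint of $e$ corresponds to a side of $\eps_e$. Say that a triple $\theta$ is \textbf{near} a point $t\in T_+$ if $\pi(\theta(W_b))$ is within $v_b$ of $t$. Since $4v_b<\delta/3$, Lemma \ref{lem:side} gives the following.
\begin{itemize}
\item[$(*)$] If $\theta$ is near $t$, and the projection of $t$ to $\pi(e)$ is within $v_b$ of an endpoint, then $\theta(Y)$ is on the corresponding side of $\eps_e$.
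\end{itemize}
Every point of $T_+$ has a triple near it. For each vertex $z$ of $U$ or $Z$, equivariantly choose a triple $\theta_z$ near $\pi(z)$. For a vertex $x=ao$ of $X$ put $\theta_x=a\theta_o$. This triple is near $\pi f(x)$.

\emph{From $X$ to $\overline U$.} By Proposition \ref{prop:unfold}(b), $f$ sends vertices of $X$ to vertices of $U$. Form $\Cyl(f)$, and let $\sigma$ be the pinning that assigns $\theta_a$ to each vertex $a$. Then $\sigma_X$ is the identity on $X^{(0)}$, so $R_\sigma(X)=X$ by Lemma \ref{lem:tracks}(c).

Suppose the $f$-image of an edge of $X$ contains a long edge $E$, and let $z$ be a vertex of this image. The image embeds in $W_b$, so $h(z)$ projects to an endpoint of $h(E)$. By Lemma \ref{lem:proj}(a),
\begin{equation}\label{eq:endpoint}
\text{$\pi(z)$ projects to $\pi(E)$ within $v_b$ of the endpoint on the side of $z$.}
\end{equation}
By $(*)$, the placement $\sigma_Y$ satisfies the hypothesis of Lemma \ref{lem:tracks}(d). So $R_\sigma(Y)$ collapses to $\overline U$, and Corollary \ref{cor:lip} gives
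\begin{equation}\label{eq:first}
d(X,\overline U)\leq d(X,Y)+1.
\end{equation}

\emph{A second cylinder.} The edges of $\overline U$ are the long edges of $U$. For each vertex $u$ of $\overline U$, equivariantly choose an incident edge $E(u)$. Let $E=[u,u']$ be an edge of $\overline U$. By Lemma \ref{lem:leaves}(a) there is a sequence of edges
\[
E(u)=E_0,\ \dots,\ E_i=E,\quad E_{i+1}=E,\ \dots,\ E_n=E(u'),
\]
where $E_0,\dots,E_i$ are incident to $u$, the others are incident to $u'$, and consecutive edges lie on a common leaf. Subdivide $E$ into $n$ edges and label the vertices in order by $E_0,\dots,E_n$. Doing this equivariantly gives a subdivision $S$ of $\overline U$, in which each vertex $v$ has a label $E(v)$. Let $c\colon S\to\overline U$ be the collapse that keeps, in each $E$, only the edge between the vertices numbered $i$ and $i+1$. Then $c(v)$ is always an endpoint of $E(v)$.

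Define $p\colon S^{(0)}\to Z^{(0)}$ by $p(v)=m_{E(v)}$. Orient the edges of $X$ equivariantly. The map $f$ is onto, so for each $v$ we can equivariantly choose an oriented edge $[x_v,y_v]$ of $X$ whose image contains $E(v)$. Also equivariantly choose a triple $\eta_v$ with center $c(v)$ in $\overline U$. We define three pinnings of $\Cyl(p)$. All of them assign $\theta_z$ to a vertex $z$ of $Z$. To a vertex $v$ of $S$ they assign
\[
\sigma^0(v)=\theta_{x_v},\qquad
\sigma^1(v)=\med(\theta_{x_v},\theta_{y_v},\eta_v),\qquad
\sigma^2(v)=\med(\theta_{x_v},\theta_{y_v},\theta_{p(v)}).
\]

\emph{From $\overline U$ to $Z$.} We evaluate these pinnings in $\overline U$, in $X$, and in $Y$.

In $\overline U$, the centers of $\theta_{x_v}$ and $\theta_{y_v}$ lie on opposite sides of $E(v)$. So $\sigma^1$ places $v$ at $c(v)$, and $R_{\sigma^1}(\overline U)=\overline U$ by Lemma \ref{lem:tracks}(c).

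In $X$, the pinning $\sigma^0$ places $v$ at $x_v$, and each of $\sigma^1,\sigma^2$ places it at $x_v$ or $y_v$. Two applications of Lemma \ref{lem:tracks}(b) give $d(R_{\sigma^1}(X),R_{\sigma^2}(X))\leq4$.

In $Y$, we check the hypothesis of Lemma \ref{lem:tracks}(d) for $\sigma^2$ and $\overline Z$. Let $[v,v']$ be an edge of $S$ and let $e\subset[p(v),p(v')]$ be an edge of length at least $\delta$. The path $[p(v),p(v')]$ lies on a leaf $L$ through $E(v)$ and $E(v')$, so it embeds in $T_+$. By $(*)$, every vertex of the path is placed on the required side of $\eps_e$.

It remains to consider $v$, since $v'$ is symmetric. In $T_+$, the segment $\pi(e)$ lies on $L$ to one side of the midpoint $\pi(p(v))$ of $\pi(E(v))$. By \eqref{eq:endpoint}, one of $\pi f(x_v)$ and $\pi f(y_v)$ projects to $L$ on the other side of that midpoint. It therefore projects to the same endpoint of $\pi(e)$ as $\pi(p(v))$ does. By $(*)$, two of the three centers defining $\sigma^2_Y(v)$ lie on the required side of $\eps_e$, and so does their median.

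Thus $R_{\sigma^2}(Y)$ collapses to $\overline Z$, and is within distance $2$ of $Z$. Corollary \ref{cor:lip}, applied to $\sigma^1$ and $\sigma^2$, gives
\[
d(\overline U,Z)\leq d(\overline U,X)+4+d(X,Y)+2.
\]
Together with \eqref{eq:first}, this gives $d(X,Z)\leq3\,d(X,Y)+8$.
\end{proof}

\subsection{Displacement and conjugators}

Let $Z$ be a weak train track. The vertex $Z\phi^i$ is represented by a weak train track of volume $\lambda^{-i}\vol(Z)$. So for any integer $m\geq0$, Theorem \ref{thm:main} has the following consequence.
\begin{itemize}
\item[$(**)$] If $\lev(Y)\geq\lev(X)+2\kappa+1+m$, then $d(X,Z\phi^i)\leq3\,d(X,Y)+12$ for $m+1$ consecutive integers $i$.
\end{itemize}
Take $m=0$ and $Y=X\phi^{2\kappa+1}$. Since $\phi$ has infinite order, $d(X,X\phi)\geq1$. We obtain, for every vertex $X$ and every $Z\in\Av$,
\begin{equation}\label{eq:orbit}
\min_{i\in\ZZ}d(X,Z\phi^i)\leq(6\kappa+15)\,d(X,X\phi).
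\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:bundle}]
We first show that the levels of adjacent vertices differ by a bounded amount. If they differ by at least $2\kappa+1+m$, then $(**)$ gives $d(Z,Z\phi^m)\leq30$. Only finitely many conjugacy classes in $\out$ contain an element that moves some vertex by at most $30$. So the stretch factor $\lambda^m$ of $\phi^m$ is bounded. Since bounded numbers are $\preceq1$, the integer $m$ is bounded.

(i) The lower bound is the triangle inequality. For the upper bound, follow a geodesic from $Z$ to $Z\phi^n$, along which the level increases by $n$. Cut it each time the level has risen by at least $2\kappa+2$ since the previous cut. Each rise is at most a bounded number $B$, so we get at least $\lfloor n/B\rfloor$ complete subpaths. If one of them has length $l\geq1$, then $(**)$ with $m=1$ gives $d(Z,Z\phi)\leq6l+24\leq30l$. Summing over the subpaths and letting $n\to\infty$ yields $d(Z,Z\phi)\leq30B\,\tau(\phi)$.

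(ii) Apply \eqref{eq:orbit} with $X=Z'$, and then apply (i) to $Z'$.

(iii) We may assume $n>0$. The upper bound follows from (i) and the triangle inequality. For the lower bound, we always have $d(X,X\phi^n)\geq n\tau(\phi)$. Moreover, $\phi^n$ is fully irreducible with axis bundle $\Av$, and $\kappa$ depends only on $r$. So \eqref{eq:orbit} for $\phi^n$ gives $d(X,\Av)\leq(6\kappa+15)\,d(X,X\phi^n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conj}]
Fix a base vertex $X_0$ of $\K$. The displacement of $X_0\psi^{-1}$ by $\phi$ is $d(X_0,X_0\phi')$. Apply \eqref{eq:orbit} to $X_0$ and to $X_0\psi^{-1}$, with the same $Z$. For some $j$ we get
\[
d(X_0\phi^j\psi,X_0)=d(X_0\phi^j,X_0\psi^{-1})\leq(6\kappa+15)\big(d(X_0,X_0\phi)+d(X_0,X_0\phi')\big).
\]
The orbit map is a quasi-isometry and $|\phi|\geq1$, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro}]
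By cocompactness, some conjugate $\phi_0$ of $\phi$ has its axis bundle within a bounded distance of $X_0$. By Theorem \ref{thm:bundle}(i), $|\phi_0|$ is at most a uniform multiple of $\tau(\phi)$. Also $n\tau(\phi)\leq d(X_0,X_0\phi_0^n)$, which is at most a uniform multiple of $|\phi_0^n|$. This proves (i).

For (ii), note that $\tau(\phi^{-1})=\tau(\phi)$. By Theorem \ref{thm:bundle}(i), $\phi$ displaces each point of $\mathcal A_{\phi^{-1}}$ by at most a bounded multiple of $\tau(\phi)$. Apply \eqref{eq:orbit}, and then exchange $\phi$ and $\phi^{-1}$.
\end{proof}

\section{Examples}

The first example shows that Theorem \ref{thm:conj} is sharp. The second shows how far the word metric can be from the Lipschitz metric along an axis.

\begin{ex}[The linear bound is optimal]\label{ex:sharp}
The centralizer of a fully irreducible $\phi$ is virtually cyclic \cite{bfh97}, so $\phi$ has conjugates $\phi'$ of arbitrarily large word length. Any $\psi$ with $\phi'=\psi^{-1}\phi\psi$ satisfies $|\psi|\geq(|\phi'|-|\phi|)/2$.
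\end{ex}

\begin{ex}[Word length and stretch factor]
For $m\geq1$, define a fully irreducible $\phi_m\in\mathrm{Out}(F_2)=\mathrm{GL}_2(\ZZ)$ by $\phi_m(a)=a^mb$ and $\phi_m(b)=a$. Its stretch factor lies between $m$ and $m+1$, so its translation length in the Lipschitz metric is about $\log m$. On the other hand,
\[
\phi_m^2=\begin{pmatrix}1&1\\0&1\end{pmatrix}^m\begin{pmatrix}1&0\\1&1\end{pmatrix}^m
\]
translates the tree dual to the Farey tessellation by $2m$. Thus $\tau(\phi_m)$ is comparable to $m$, and a single period of an axis can be exponentially longer in the word metric than in the Lipschitz metric.
\end{ex}

\end{document}
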